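\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\allowdisplaybreaks

\begin{document}
\title{On the Rayleigh--Jeans law for Bose gases after condensation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The isotropic Boltzmann--Nordheim equation for hard sphere bosons has global measure solutions, which can develop a Dirac mass at zero energy in finite time. Numerical and formal studies predict that from then on the thermal cloud behaves like $a(t)/x$ at small energies $x$, and that $a(t)$ governs the growth of the condensate. We prove this prediction for the full equation and for every conservative weak solution, at almost every time after the onset of condensation, with the limit $x\to0$ taken in the mean. We also show that at every time after the onset, the thermal cloud is absolutely continuous and bounded from below by $c/x$ near the origin. No smallness, regularity or cut-off is assumed. In the presence of a condensate, the collision operator is the sum of a three-wave operator $C_{12}$ and a four-wave operator $C_{22}$. Following an idea of Soffer and Tran, we use the signed terms of $C_{12}$ to control $C_{22}$, here at small rather than large energies. The new tools are a comparison principle with convex barriers and an H-theorem with a singular weight.
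\end{abstract}

{\bf Keywords:} Quantum kinetic theory; Bose--Einstein condensate; Boltzmann--Nordheim equation; Rayleigh--Jeans spectrum; comparison principle.

\section{Introduction}

The kinetic theory of quantum gases begins with the equation of Nordheim \cite{Nordheim} and of Uehling and Uhlenbeck \cite{UU}. For bosons, its equilibria at low temperature contain a Dirac mass at zero energy, the Bose--Einstein condensate. A dynamical picture of condensation was proposed by Semikoz and Tkachev \cite{ST1,ST2} and by Lacaze, Lallemand, Pomeau and Rica \cite{LLPR}, and was put in mathematical terms by Spohn \cite{Spohn}. It has three stages. First, the solution blows up and a condensate appears. Next, the non-condensed atoms adopt the Rayleigh--Jeans spectrum at low energies, and this spectrum feeds the condensate. Finally, the gas relaxes to equilibrium. There are now rigorous theories of the first stage \cite{Lu13,EV,Lu14} and of the third \cite{Lu05,Lu16,CaiLu}; see also \cite{LuoLiu} for recent work on condensation. This paper concerns the second stage.

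Let us recall the equation. Denote by $f(t,x)$ the occupation number at energy $x>0$ of a spatially homogeneous, isotropic gas of hard spheres, and write $f_i=f(t,x_i)$. In suitable units,
\begin{equation}\label{BN}
\sqrt{x_1}\,\partial_tf_1=\iint W\,\big[f_3f_4(1+f_1+f_2)-f_1f_2(1+f_3+f_4)\big]\,dx_2dx_3,
\end{equation}
where
$$x_4=x_1+x_2-x_3,\qquad W=W(x_1,x_2,x_3)=\min\{x_1,x_2,x_3,(x_4)_+\}^{1/2}.$$

\bigskip
{\bf The equation with a condensate}
\bigskip

To go past the blow-up, one replaces $\sqrt x f\,dx$ by a measure $G_t$ on $[0,\infty)$. We write
$$G_t=n(t)\delta_0+\sqrt x\,F_t(dx),$$
where $n(t)$ is the mass of the condensate and the measure $F_t$ on $(0,\infty)$ describes the thermal cloud. For a test function $\varphi$, set
$$\Lambda\varphi(x,y)=\varphi(x+y)+\varphi(|x-y|)-2\varphi(x\vee y),\qquad
\Delta\varphi=\varphi(x_3)+\varphi(x_4)-\varphi(x_1)-\varphi(x_2),$$
and
\begin{align}
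\langle C_{12}[F],\varphi\rangle&=\iint\Lambda\varphi\,F(dx)F(dy)+\int\Big(2\int_0^x\varphi-x\varphi(x)-x\varphi(0)\Big)F(dx),\label{C12}\\
\langle C_{22}[F],\varphi\rangle&=\iiint W\Delta\varphi\,F(dx_1)F(dx_2)\Big(F(dx_3)+\frac12dx_3\Big).\label{C22}
\end{align}
The operator $C_{12}$ collects the collisions which involve a condensed atom, and $C_{22}$ collects the others.

\begin{definition}\label{Def}
A conservative weak solution of \eqref{BN} is a weakly continuous family $(G_t)_{t\ge0}$ of nonnegative measures on $[0,\infty)$, with constant finite mass $N=\int dG_t$ and constant finite energy $E=\int x\,dG_t$, such that for all $\varphi\in C^2_b([0,\infty))$ and $t\geq0$,
\begin{equation}\label{Weak}
\int\varphi\,dG_t=\int\varphi\,dG_0+\int_0^t\Big(n(s)\langle C_{12}[F_s],\varphi\rangle+\langle C_{22}[F_s],\varphi\rangle\Big)ds .
\end{equation}
\end{definition}

This is the notion of solution of \cite{Lu04,EV}, with the atom at the origin written separately as in \cite{CE}. The integrals \eqref{C12} and \eqref{C22} converge absolutely and are bounded in terms of $N$, $E$ and $\|\varphi\|_{C^2}$. Lu \cite{Lu04} proved that a solution exists for every initial measure of finite mass and energy. We exclude the trivial case $E=0$ and define the time of onset
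$$t_c=\inf\{t\ge0:\ n(t)>0\}.$$
It is finite for large classes of data, including bounded ones \cite{Lu13,EV}.

The prediction for the second stage is that, for $t>t_c$, the measure $F_t$ has a density and
\begin{equation}\label{RJ}
f(t,x)\sim\frac{a(t)}x\quad\mbox{as }x\to0,
\end{equation}
with a flux of mass into the condensate proportional to $n(t)a(t)^2$. Other power laws are natural for \eqref{BN}. The simulations show $x^{-1.23\dots}$ at the blow-up time \cite{LLPR}. When the interaction with the condensate is ignored, there are local solutions which behave like the Kolmogorov--Zakharov spectrum $x^{-7/6}$ \cite{EMV}.

To our knowledge, the rigorous results on \eqref{RJ} out of equilibrium concern models from which $C_{22}$ has been removed. Spohn \cite{Spohn} derived the growth law of the condensate by assuming \eqref{RJ}. Kierkels and Vel\'azquez \cite{KV1,KV2} studied the quadratic part of $C_{12}$ and its self-similar solutions. Cort\'es and Escobedo \cite{CE} constructed global measure solutions for the system with $C_{12}$ alone; they bounded negative moments in a time-integrated sense, and described the flux as a measure in time. Escobedo analyzed the linearization of that system \cite{Esc1}, and constructed local classical solutions of the three-wave equation for data which already have the form \eqref{RJ} \cite{Esc2}. The regularity theory of \cite{Lu14} for the full equation applies before condensation. We know of no earlier result which determines the low energy behavior of a general solution of \eqref{Weak}, or which shows that its singular part consists of the condensate only.

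Our starting point is the work of Soffer and Tran \cite{SofferTran} on another model of the form $C_{12}+C_{22}$, with the Bogoliubov dispersion law, a constant condensate, and a cut-off on $C_{22}$ at small momenta. Their idea is that $C_{22}$ may be estimated crudely, because the signed terms of $C_{12}$ are of higher order. They apply it at large energies, first in a superlinear differential inequality for moments, and then in a one-sided estimate for a difference in a weighted $L^1$ norm. In \eqref{Weak} there is no cut-off, and the difficulty is at the origin. But the same ordering holds there: on a spectrum $a/x$, the collision rate of $C_{12}$ is of order $na/\sqrt x$, while that of $C_{22}$ is of order $a^2$. We carry out both steps at small energies, and combine them with a new entropy inequality.

Let us define
$$M(t)=\int x\,F_t(dx)=\int\sqrt x\,dG_t\le\sqrt{NE},$$
which is a continuous function of $t$. Our main result reads as follows.

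\begin{theorem}\label{Main}
Let $G$ be any conservative weak solution of \eqref{BN} with $E>0$ and $t_c<\infty$.
\begin{itemize}
\item[(i)] For every $t>t_c$, one has $n(t)>0$ and $F_t=f(t,x)dx$. For every compact interval $I\subset(t_c,\infty)$ there is $c>0$ such that
$$xf(t,x)\ge c\qquad\mbox{for all }t\in I\mbox{ and a.e. }x\in(0,c).$$
\item[(ii)] There is a function $a\in L^2_{loc}(t_c,\infty)$, locally bounded away from $0$, such that
\begin{equation}\label{MainLimit}
\lim_{r\to0}\frac1r\int_0^r\big|xf(t,x)-a(t)\big|\,dx=0
\end{equation}
for a.e. $t>t_c$, and in $L^p_{loc}(t_c,\infty)$ for $1\le p<2$. In particular, $G_t((0,r])\sim2a(t)\sqrt r$ as $r\to0$, for a.e. $t>t_c$.
\item[(iii)] The function $n$ is locally of bounded variation, the singular part of $dn$ is nonnegative, and for a.e. $t>t_c$,
\begin{equation}\label{Growth}
n'(t)=n(t)\Big(\frac{\pi^2}6\,a(t)^2-M(t)\Big).
\end{equation}
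\end{itemize}
\end{theorem}

For the equilibrium $f=(e^{x/T}-1)^{-1}$, one has $a=T$ and $M=\pi^2T^2/6$, in agreement with \eqref{Growth}.

The lower bound in (i) rests on a comparison principle. For two measures on $(0,\infty)$, define the measure $F*F'$ on $(0,\infty)$ by
$$\int\varphi\,d(F*F')=\iint\big[\varphi(x+y)+\varphi(|x-y|)\big]F(dx)F'(dy),\qquad\varphi\in C_c(0,\infty).$$
If $F'$ has a density $w$, then $F*w$ has the density $\int[w(x+y)+w(|x-y|)]F(dy)$. On bounded functions, the quadratic part of $C_{12}$ is
\begin{equation}\label{Q}
Q[\psi](x)=(\psi*\psi)(x)-4\psi(x)\int_0^x\psi .
\end{equation}
We call a function $\psi(t,x)$ \emph{admissible} on $I$ if it is bounded, Lipschitz in $x$ uniformly in $t$, and absolutely continuous in $t$, with $|\partial_t\psi|$ bounded by an integrable function of $t$.

\begin{theorem}\label{Comp}
Let $G$ be as in Theorem \ref{Main} and let $I=[t_0,t_1]\subset(t_c,\infty)$. There is a nonnegative $A\in L^1(I)$ with the following property. Let $x_0\in(0,1]$, $c_0>0$ and an admissible function $\psi\ge0$ satisfy:
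\begin{itemize}
\item[$(\mathfrak A)$] $\psi(t,\cdot)$ is convex and vanishes on $[x_0,\infty)$, and $x\psi\le1$;
\item[$(\mathfrak B)$] $F_{t_0}\ge\psi(t_0,x)dx$, and $F_t((x_0,\infty))\ge c_0$ for all $t\in I$;
\item[$(\mathfrak C)$] almost everywhere on $\{\psi>0\}$,
$$\sqrt x\,\big(\partial_t\psi+(\partial_t\psi)_++A\psi\big)\le n\Big(Q[\psi]+2\int_x^\infty\psi+c_0\Big).$$
\end{itemize}
Then $F_t\ge\psi(t,x)dx$ for all $t\in I$.
\end{theorem}

\begin{remark}
The loss term in \eqref{Q} is nonlocal, so $Q$ does not preserve order in general. Convexity of the barrier makes up for this. As in \cite{SofferTran}, we test the equation for a difference against its sign. The weight we use is the barrier itself, a device familiar from sublinear elliptic equations \cite{BK}.
\end{remark}

\begin{remark}
The usual entropy gives too little weight to small energies to detect \eqref{RJ}. We use $\int x^{-1/2}\log f\,dx$ instead. On the spectrum $1/x$, its production by $C_{12}$ gives the same weight to all dyadic scales, and it is nonnegative up to a boundary term. The computation is in the spirit of Picone's identity and of Moser's logarithmic estimate \cite{Moser}.
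\end{remark}

\begin{remark}
We do not prove that \eqref{MainLimit} holds at every time or pointwise in $x$, nor that the singular part of $dn$ vanishes. Uniqueness of weak solutions is neither used nor claimed.
\end{remark}

The paper is organized as follows.
\begin{itemize}
\item Section \ref{Sec2} contains the proof of Theorem \ref{Main}.
\begin{itemize}
\item In Section \ref{SecMom}, we derive from $C_{12}$ a Riccati inequality for the mass near the origin.
\item In Section \ref{SecGain}, we use these bounds to split $C_{22}$ into gain and loss terms, and we renormalize the equation.
\item In Section \ref{SecLow}, we construct barriers and obtain part (i).
\item In Section \ref{SecH}, we prove the weighted H-theorem, and show that its dissipation controls the flux.
\item In Section \ref{SecProof}, we rescale around a typical time and obtain parts (ii) and (iii).
\end{itemize}
\item Section \ref{Sec3} contains the proof of Theorem \ref{Comp}. It uses only Sections \ref{SecMom} and \ref{SecGain}.
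\end{itemize}

\section{The Boltzmann--Nordheim equation after condensation}\label{Sec2}

From now on, $G$ is as in Theorem \ref{Main} and $I=[t_0,t_1]$ is a compact subinterval of $(t_c,\infty)$. Constants $c,C>0$ may depend on $G$ and $I$, and may change from line to line. We denote by $f(t,x)$ a jointly measurable density of the absolutely continuous part of $F_t$.

\subsection{Finite time moment estimates near the origin}\label{SecMom}

For $r>0$, let $\varphi_r(x)=(1-x/r)_+^3$ and
\begin{align*}
m_r&=\int\varphi_r\sqrt x\,F(dx),&\Pi_r&=\iint\Lambda\varphi_r\,F(dx)F(dy),\\
U_r&=F((r/2,r]),&\Theta_r&=\int\min\{1,\sqrt{x/r}\}\,F(dx).
\end{align*}
Note that $m_r\le G((0,r])\le\sqrt r\,\Theta_r$.

\subsubsection{The balance of mass}

\begin{lemma}\label{Balance}
For $0<r\le1$ and a.e. $t>0$,
\begin{equation}\label{Bal}
\frac d{dt}(n+m_r)=n\Pi_r-nM+\cR_r,
\end{equation}
where, with $C$ depending only on $N$ and $E$,
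\begin{equation}\label{BalBounds}
\Pi_r\ge\frac18U_r^2,\qquad\cR_r\ge-Cm_r,\qquad|\cR_r|\le C\sqrt r\,(1+\Theta_r)^3 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\varphi_r$ is convex, $\Lambda\varphi_r\ge0$. If $r/2<y\le x\le r$ and $s=1-x/r$, then $\Lambda\varphi_r\ge(s+\frac12)^3-2s^3\ge\frac18$. This proves the first bound. By \eqref{Weak}, identity \eqref{Bal} holds with
$$\cR_r=n\int\Big(2\int_0^x\varphi_r-x\varphi_r(x)\Big)F(dx)+\langle C_{22}[F],\varphi_r\rangle .$$
The first integrand lies between $0$ and $2\min\{x,r\}\le2\sqrt{rx}$.

For the quadratic part of $C_{22}$, we have
\begin{equation}\label{Wint}
\int W\,dx_3\le x_1\sqrt{x_2}+\sqrt{x_1}\,x_2,
\end{equation}
so the terms containing $\varphi_r(x_1)$ and $\varphi_r(x_2)$ lie in $[-Cm_r,0]$. The other two terms lie in $[0,C\sqrt r]$, because
$$\int W\big(\varphi_r(x_3)+\varphi_r(x_4)\big)dx_3\le2\sqrt{x_1\wedge x_2}\,\min\{r,x_1+x_2\}\le C\sqrt{rx_1x_2}.$$

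For the cubic part, let $x\le y\le z$ be the numbers $x_1,x_2,x_3$ in increasing order. The average of $W\Delta\varphi$ over all permutations is one third of
\begin{align*}
&\sqrt x\,\big[\varphi(z+y-x)+\varphi(z-y+x)-2\varphi(z)\big]\\
&\qquad+\sqrt{(x+y-z)_+}\,\big[\varphi(z)+\varphi(x+y-z)-\varphi(x)-\varphi(y)\big].
\end{align*}
This is nonnegative for convex $\varphi$, which is the monotonicity property used in \cite{Lu13,EV}. For an upper bound, suppose $W\Delta\varphi_r\ne0$. Then one of the four energies is less than $r$, so $W\le\sqrt{x\wedge r}$. Moreover $\min\{|x_1-x_3|,|x_2-x_3|\}\le y$, so $|\Delta\varphi_r|\le C\min\{1,y/r\}$. Therefore
$$W|\Delta\varphi_r|\le C\sqrt r\prod_{i=1}^3\min\{1,\sqrt{x_i/r}\},$$
and the cubic part is at most $C\sqrt r\,\Theta_r^3$.
\end{proof}

The next statement is close to estimates of \cite{Lu13,KV1,CE}.

\begin{corollary}\label{Cor}
The functions $e^{Ct}n(t)$ and $n(t)+Ct$ are nondecreasing for $C$ large. In particular, $n\ge n_0>0$ on $[t_0,t_1+1]$. Moreover,
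$$\Gamma(t):=\Big(\int x^{1/6}F_t(dx)\Big)^2\in L^1(I).$$
\end{corollary}

\begin{proof}
By Lemma \ref{Balance}, $e^{Ct}(n+m_r)$ is nondecreasing. Letting $r\to0$ and using $n\le N$, we get the first claim. Integrating \eqref{Bal} over $I$ then gives $\int_IU_r^2dt\le C$ for all $r\le1$. Finally,
$\sqrt\Gamma\le N+\sum_{j\ge0}2^{-j/6}U_{2^{-j}}$.
\end{proof}

\subsubsection{A maximal inequality}

\begin{proposition}\label{Max}
There is a function $\sigma^*\ge1$ on $I$, with $|\{\sigma^*>\lambda\}|\le C/\lambda$ for all $\lambda>0$, such that
\begin{equation}\label{Cone}
G_s((0,r])\le C\Big(\sqrt{r\sigma^*(t)}+\sigma^*(t)|s-t|\Big)\qquad\mbox{for all }s,t\in I,\ r>0.
\end{equation}
In particular, $Z(t):=\sup_{r>0}r^{-1/2}G_t((0,r])$ belongs to $L^p(I)$ for every $p<2$.
\end{proposition}

\begin{proof}
Let $\sigma$ be the Stieltjes measure of $n(t)+Ct$, restricted to $[t_0,t_1+1]$. If $C$ is large, Lemma \ref{Balance} gives, for $s\le s'$ in this interval and $r\le1$,
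$$m_r(s')\ge m_r(s)-\sigma([s,s'])+\frac{n_0}8\int_s^{s'}U_r^2 .$$
Put $y_r=\sum_{j\ge0}2^{-j/2}m_{2^{-j}r}$. Then $y_r\le CG((0,r])\le C\sqrt r\sum_j2^{-j/2}U_{2^{-j}r}$. By the Cauchy--Schwarz inequality, there are constants $C_1,c_1>0$ with
\begin{equation}\label{Ric}
y_r(s')\ge y_r(s)-C_1\sigma([s,s'])+\frac{c_1}r\int_s^{s'}y_r^2 .
\end{equation}
Define $\sigma^*(t)=1+\sup_{h>0}\sigma([t-h,t+h])/h$. The bound on its level sets is the Hardy--Littlewood inequality.

Let $s\in I$, $y=y_r(s)>0$ and $\tau=2r/(c_1y)$. If $\tau>1$, then $y\le C\sqrt r$. Suppose that $\tau\le1$ and $C_1\sigma([s,s+\tau])\le y/2$. By \eqref{Ric}, the bounded function $Y(s')=y/2+\frac{c_1}r\int_s^{s'}y_r^2$ satisfies $Y'\ge\frac{c_1}rY^2$ on $[s,s+\tau]$. This forces $1/Y(s+\tau)\le0$, which is absurd. Hence, when $\tau\le1$,
$$y\le2C_1\sigma([s,s+\tau])\le2C_1\sigma^*(t)\Big(|s-t|+\frac{2r}{c_1y}\Big).$$
In both cases $y$ is bounded by the right hand side of \eqref{Cone}. Since $G_s((0,r/2])\le8y_r(s)$, this proves \eqref{Cone} for $r\le1/2$. For larger $r$, we use $G_s((0,r])\le N$.
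\end{proof}

Since $U_r\le\sqrt2\,Z$ for all $r>0$, a dyadic decomposition gives
\begin{equation}\label{Zbound}
\int\min\Big\{\frac yx,\frac xy\Big\}^{1/4}F(dy)\le CZ\qquad\mbox{for all }x>0 .
\end{equation}

\subsection{Gain and loss operators}\label{SecGain}

\subsubsection{Estimating $C_{22}$}

Corollary \ref{Cor} allows us to separate the terms of \eqref{C22}. For $x,y,z>0$, let
\begin{gather*}
d=|y-z|,\qquad W_+=\min\{x,y,z\}^{1/2},\qquad W_-=\min\{(x-d)_+,y,z\}^{1/2},\\
\ell(x;y,z)=W_++W_--W(y,z,x).
\end{gather*}

\begin{lemma}\label{C22Split}
For $\varphi\in C_c^2(0,\infty)$ and a.e. $t\in I$,
$$\langle C_{22}[F],\varphi\rangle=\int\varphi\,dH-\int\varphi\,\nu\,dF,$$
where
\begin{align}
\int\varphi\,dH&=\iiint W\varphi(x_4)\,F(dx_1)F(dx_2)\big(F(dx_3)+dx_3\big),\label{H}\\
\nu(x)&=\iint\ell(x;y,z)F(dy)F(dz)+\nu_0(x),\qquad0\le\nu_0(x)\le C(\sqrt x+x).\label{nu}
\end{align}
The measure $H$ has mass $O(\Gamma)$ on each compact subset of $(0,\infty)$. Moreover, $\ell=W_-$ if $x\le y\vee z$, and
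\begin{equation}\label{ell}
0\le\ell(x;y,z)\le2\min\{x,y,z\}^{1/2}\,\one_{|y-z|<x}\le2(xyz)^{1/6}.
\end{equation}
\end{lemma}

\begin{proof}
We have $W\le(x_ix_jx_k)^{1/6}$ for any three of the four energies. Also, if $x_4$ is in the support of $\varphi$, then $x_1\vee x_2$ is bounded from below. So each term of \eqref{C22} converges separately, and $H$ is locally $O(\Gamma)$. The formulas follow by symmetry, with $\nu_0(x)=\iint W(x,y,z)F(dy)dz$, which is bounded by \eqref{Wint}.

Let $y\le z$. If $x\le z$, then $W(y,z,x)=W_+$, so $\ell=W_-$. If $x>z$, then $W_\pm=\sqrt y$ and $0\le W(y,z,x)\le\sqrt y$. This gives \eqref{ell}.
\end{proof}

\subsubsection{Renormalization}

The loss term of $C_{12}$ is infinite when $f\sim a/x$. We therefore set apart the collisions with atoms of energy at most $\delta$. Let $F_\delta=\one_{(\delta,\infty)}F$ and
$$\cL_\delta h(x)=2n\int_{(0,\delta]}\big[h(x+y)+h(x-y)-2h(x)\big]F(dy).$$
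In the sense of distributions on $\{x>2\delta\}$, equation \eqref{Weak} becomes
\begin{equation}\label{Strong}
\sqrt x\,\partial_tF=\cL_\delta F+P_\delta-\nu_\delta F,
\end{equation}
with
\begin{align*}
P_\delta&=nF_\delta*F_\delta+2nF((x,\infty))dx+H,\\
\nu_\delta&=2n\big[F((\delta,x])+F((\delta,x))\big]+nx+\nu .
\end{align*}
We write $P^{ac}_\delta$ for the density of the absolutely continuous part of $P_\delta$. Since $\int_{(0,\delta]}yF(dy)\le N\sqrt\delta$,
\begin{equation}\label{Lsmall}
\|\cL_\delta h\|_{L^p}\le C\sqrt\delta\,\|h'\|_{L^p},\qquad p=1,\infty .
\end{equation}

\begin{lemma}\label{Ren}
Let $\beta\in C^1(\mathbb R)$ be concave and nondecreasing, with $(1+s_+)\beta'(s)$ bounded. Alternatively, let $\beta(s)=\min\{s,0\}$ and $\beta'=\one_{s<0}$. Let $\psi$ and $\omega\ge0$ be admissible, with $\omega(t,\cdot)$ supported in a fixed compact subset of $(0,\infty)$. Then, for small $\delta$ and all $s<t$ in $I$,
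\begin{align*}
\Big[\int\sqrt x\,\omega\,\beta(f-\psi)\,dx\Big]_s^t\ge{}&\int_s^t\!\!\int\sqrt x\,\partial_t\omega\,\beta(f-\psi)\\
&+\int_s^t\!\!\int\omega\,\beta'(f-\psi)\big(P^{ac}_\delta-\nu_\delta f-\sqrt x\,\partial_t\psi\big)-C\sqrt\delta .
\end{align*}
The constant depends on $\omega$ and $\|\beta'\|_\infty$, and it depends on $\psi$ only through $\|\partial_x\psi\|_\infty$.
\end{lemma}

\begin{proof}
We use a commutator argument in the manner of \cite{DL}. All norms are taken on a compact interval of $(0,\infty)$ which contains the support of $\omega$ in its interior. Let $\zeta_\epsilon$ be an even mollifier, let $\star$ be the usual convolution, and put $f^\epsilon=x^{-1/2}\zeta_\epsilon\star(\sqrt xF)$. The function
$$\zeta_\epsilon\star F-f^\epsilon=\int\zeta_\epsilon(x-x')\big(1-\sqrt{x'/x}\big)F(dx')$$
is bounded in $W^{1,1}$, uniformly in $\epsilon$ and $t$. By \eqref{Strong} and \eqref{Lsmall}, the function $h=f^\epsilon-\psi$ satisfies
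$$\sqrt x\,\partial_th=\cL_\delta h+\zeta_\epsilon\star P_\delta-\zeta_\epsilon\star(\nu_\delta F)-\sqrt x\,\partial_t\psi+O_{L^1}(\sqrt\delta).$$

Suppose first that $\beta\in C^1$, and multiply by $\omega\beta'(h)$. By concavity, the symmetry of $\cL_\delta$, and \eqref{Lsmall},
$$\int\omega\beta'(h)\cL_\delta h\ge\int\omega\,\cL_\delta\beta(h)=\int\big(\beta(h)-\beta(-\psi)\big)\cL_\delta\omega+\int\omega\,\cL_\delta\beta(-\psi)\ge-C\sqrt\delta .$$

Now let $\epsilon\to0$. The mollifications of a measure converge almost everywhere to the density of its absolutely continuous part. The terms with $\beta(h)$ converge by Vitali's theorem, since $f^\epsilon$ is bounded in $L^1$ and $\beta$ grows at most logarithmically. For the gain term we use Fatou's lemma. For the loss term we use dominated convergence, since
$$0\le\beta'(h)\,\zeta_\epsilon\star(\nu_\delta F)\le C\|\nu_\delta\|_\infty\,\beta'(f^\epsilon-\psi)f^\epsilon\le C\|\nu_\delta\|_\infty\in L^1(I).$$
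The term with $\partial_t\psi$ is also dominated. The case $\beta(s)=\min\{s,0\}$ follows by taking $C^1$ functions $\beta_k\to\beta$ with $\beta_k'\uparrow\one_{s<0}$.
\end{proof}

\subsection{Lower bound and absolute continuity}\label{SecLow}

\subsubsection{Construction of the barriers}

\begin{lemma}\label{Stieltjes}
If $b(x)=\sum_is_i/(x+\mu_i)$ is a finite sum with $s_i\ge0$ and $\mu_i>0$, then
$$Q[b](x)\ge\sum_i\frac{s_i^2\mu_i^2}{(x+\mu_i)^3}.$$
\end{lemma}

\begin{proof}
Let $b_i=1/(x+\mu_i)$ and $q_{ij}=b_i*b_j-2b_i\int_0^xb_j-2b_j\int_0^xb_i$, so that $Q[b]=\sum s_is_jq_{ij}$. Consider $q_{12}$ with $\mu_1\le\mu_2$. Put $X_i=x+\mu_i$, $\Sigma=x+\mu_1+\mu_2$, and
$$\Phi(\alpha,\alpha')=\int_0^\infty\frac{dy}{(\alpha+y)(\alpha'+y)}=\frac{\log(\alpha/\alpha')}{\alpha-\alpha'}.$$
Direct integration gives
$$q_{12}=\Phi(\mu_1,X_2)+\Phi(\mu_2,X_1)+\frac1\Sigma\log\frac{X_1X_2}{\mu_1\mu_2}-\frac2{X_1}\log\frac{X_2}{\mu_2}-\frac2{X_2}\log\frac{X_1}{\mu_1}.$$
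Collecting the multiples of $\log(X_2/\mu_1)$, $\log(X_1/\mu_2)$ and $\log(X_2/X_1)$, we find
$$q_{12}=\frac{2\mu_1^2}{X_2\Sigma}\Phi(\mu_1,X_2)+\frac{2\mu_2^2}{X_1\Sigma}\Phi(\mu_2,X_1)-\frac{2(\mu_2-\mu_1)^2}{X_1X_2}\Phi(X_2,X_1).$$
The second term dominates the third, because $\Phi(\mu_2,X_1)\ge\Phi(X_2,X_1)$ and
$$(\mu_2-\mu_1)^2\,\Sigma/X_2\le(\mu_2-\mu_1)^2(1+\mu_1/\mu_2)\le\mu_2^2 .$$
Since $\Sigma\le2X_2$ and $\Phi(\mu_1,X_2)\ge1/X_2$, we get $q_{12}\ge\mu_1^2/X_2^3$. This includes the case $\mu_1=\mu_2$, and the lemma follows.
\end{proof}

We now build a barrier which starts from zero and comes arbitrarily close to a Rayleigh--Jeans spectrum in a prescribed short time.

\begin{lemma}\label{Barrier}
Let $\eta,\tau_0\in(0,1]$. There is $T>0$ such that, for every large integer $J$, there is a function $b(\tau,x)$, bounded and Lipschitz on $[0,\infty)^2$, with the following properties. For each $\tau$ it has the form of Lemma \ref{Stieltjes}, with $\sum s_i\le\eta$. It satisfies $b(0,\cdot)=0$,
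\begin{equation}\label{Sub}
0\le\sqrt x\,\partial_\tau b\le Q[b]+\eta\qquad\mbox{for }0<x\le1,
\end{equation}
and $b\ge T/(x+16^{-J})$ for $\tau\ge3\tau_0$.
\end{lemma}

\begin{proof}
For $x\in(0,1]$, let $k\ge0$ be the integer with $4^{-k-1}<x\le4^{-k}$, and let $\bar k=\min\{k,J\}$.

\medskip\noindent{\bf Step 1: A background at all scales.} Let $\alpha=\eta/200$. For $0\le\tau\le\tau_0$, set
$$b=\sum_{j=0}^J\frac{2^{-j}v_j}{x+4^{-j}},\qquad v_j=\alpha\tau+\alpha^3\tau^3j .$$
The coefficients add up to at most $\eta/2$. Since $2^{-j}\sqrt x/(x+4^{-j})\le2^{1-|j-k|}$ and $j\le\bar k+|j-k|$,
$$\sqrt x\,\partial_\tau b\le6\alpha+24\alpha^3\tau^2(1+\bar k).$$
By Lemma \ref{Stieltjes}, $Q[b]\ge\frac18\sum_{j\le\bar k}v_j^2\ge\frac18\alpha^2\tau^2(1+\bar k)$. So \eqref{Sub} holds. We freeze these terms at $\tau=\tau_0$. From then on, they contribute at least $\gamma^2\bar k^3$ to the lower bound of Lemma \ref{Stieltjes}, where $\gamma^2=\alpha^6\tau_0^6/24$.

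\medskip\noindent{\bf Step 2: One more pole.} Choose $\xi_0\ge1$ with $2\gamma^{-1}\xi_0^{-1/2}\log16\le\tau_0$, and put $T=\eta\tau_04^{-\xi_0}\le\eta/2$. For $\tau_0\le\tau\le2\tau_0$, add the term $T(\tau/\tau_0-1)/(x+16^{-\xi_0})$. Then $0\le\sqrt x\,\partial_\tau b\le\eta$.

\medskip\noindent{\bf Step 3: Moving the pole to the origin.} Let $J>\xi_0$. For $\tau\ge2\tau_0$, replace the added term by $T/(x+\mu)$, where
$$\mu=16^{-\xi},\qquad\xi'=\frac{\gamma\,\xi^{3/2}}{\log16},\qquad\xi(2\tau_0)=\xi_0 .$$
By the choice of $\xi_0$, the value $\xi=J$ is reached before $\tau=3\tau_0$. After that we keep $b$ constant, and \eqref{Sub} holds because $Q[b]\ge0$. During the motion, with $y=T\mu(x+\mu)^{-3/2}$,
$$0\le\sqrt x\,\partial_\tau b\le\gamma\xi^{3/2}y,\qquad Q[b]\ge y^2+\gamma^2\bar k^3 .$$
If $k\ge\xi$, then $\bar k\ge\xi$ and \eqref{Sub} follows from Young's inequality. If $k<\xi$, then $x>4^{-\xi-1}$ and $y\le8T2^{-\xi}$. In that case $\gamma\xi^{3/2}y\le8\gamma T\le\eta$.
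\end{proof}

\subsubsection{The Rayleigh--Jeans lower bound}

\begin{proposition}\label{Lower}
For every $t_0'\in(t_0,t_1)$ there is $c>0$ such that $xf(t,x)\ge c$ for all $t\in[t_0',t_1]$ and a.e. $x\in(0,c)$.
\end{proposition}

\begin{proof}
Each $F_t$ is nonzero because $E>0$, and $t\mapsto F_t((x,\infty))$ is lower semicontinuous. By compactness, there are $x_0,c_0\in(0,1]$ with $F_t((x_0,\infty))\ge c_0$ on $I$. With $A$ from Theorem \ref{Comp}, put
$$\kappa(t)=\exp\Big(-\int_{t_0}^tA\Big),\qquad\theta=\frac{n_0\kappa(t_1)}2 .$$
Take $b$ from Lemma \ref{Barrier}, with $\eta=\min\{x_0/2,c_0/3\}$ and $3\tau_0\le\theta(t_0'-t_0)$.

Write $b=B+h$, with $B=(b-\frac12)_+$ and $h=\min\{b,\frac12\}$. Since $b\le\eta/x$, the convex function $B$ vanishes on $[x_0,\infty)$, and $h*h\le2\|h\|_{L^2}^2\le2\eta$. Also $B*h\le\int_0^\infty B$. On $\{B>0\}$ we have $h=\frac12$, hence
$$Q[b]\le Q[B]+2\int_0^\infty B+2\eta-2\int_0^xB .$$
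Together with \eqref{Sub}, this gives
\begin{equation}\label{SubB}
0\le\sqrt x\,\partial_\tau b\le Q[B]+2\int_x^\infty B+c_0\qquad\mbox{on }\{B>0\}.
\end{equation}

Let $\psi(t,x)=\kappa(t)B(\theta(t-t_0),x)$. Conditions $(\mathfrak A)$ and $(\mathfrak B)$ are clear. The left hand side of $(\mathfrak C)$ is at most $2\kappa\theta\sqrt x\,\partial_\tau b\le n_0\kappa^2\sqrt x\,\partial_\tau b$. Since $\kappa\le1$, the right hand side of $(\mathfrak C)$ is at least $n\kappa^2$ times the right hand side of \eqref{SubB}. So $(\mathfrak C)$ holds. Applying Theorem \ref{Comp} and letting $J\to\infty$, we obtain $f\ge\kappa(t_1)(T/x-\frac12)_+$ for $t\in[t_0',t_1]$.
\end{proof}

Since $I$ is arbitrary, the lower bound holds on every compact subinterval of $(t_c,\infty)$, and in particular on $I$.

\subsubsection{Absolute continuity of the thermal cloud}

\begin{proposition}\label{AC}
For every $t>t_c$, the measure $F_t$ is absolutely continuous.
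\end{proposition}

\begin{proof}
Let $F^\perp$ be the singular part of $F$. Take $0\le\omega\in C_c^2(0,\infty)$, supported in $[\rho,\infty)$ with $\rho>0$, and let $Y(t)=\int\sqrt x\,\omega\,dF_t^\perp$. Apply Lemma \ref{Ren} with $\beta(s)=\min\{s,0\}$ and a constant $\psi$, and let this constant tend to infinity. Subtracting the result from \eqref{Strong} tested against $\omega$, we get
$$Y(t)-Y(s)\le\int_s^t\Big(\int\omega\,dP_\delta^\perp-\int\omega\nu_\delta\,dF^\perp\Big)+C\sqrt\delta .$$
The singular part of $P_\delta$ satisfies $P_\delta^\perp\le nF_\delta^\perp*F_\delta^\perp+H$. The terms of $C_{12}$ which are quadratic in $F^\perp$ recombine into $n\iint\Lambda\omega\,dF_\delta^\perp dF_\delta^\perp$, which is bounded because $|\Lambda\omega|\le C\sqrt{xy}$. Therefore
$$Y(t)-Y(s)+4n_0\int_s^t\Big(\int_\delta^\rho f\,dx\Big)\Big(\int\omega\,dF^\perp\Big)\le C\int_s^t(1+\Gamma)+C\sqrt\delta .$$
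By Proposition \ref{Lower}, $\int_\delta^\rho f\to\infty$ as $\delta\to0$, uniformly on $I$. Hence $Y=0$ almost everywhere, and $Y(t)\le Y(s)+C\int_s^t(1+\Gamma)$ for all $s<t$. Letting $s\uparrow t$ along zeros of $Y$ gives $Y(t)=0$.
\end{proof}

\subsection{A weighted H-theorem}\label{SecH}

Set $u=xf$. Fix $R_0\le\frac12$ such that $u\ge c$ and $f\ge1$ on $I\times(0,2R_0)$. For $R\le R_0$, define
$$\cD_R(t)=\iint_{0<x<z<R}\frac{(u(t,x)-u(t,z))^2}{u(t,x)\,u(t,z)}\,\frac{dx\,dz}{z^2}.$$
The measure $z^{-2}dx\,dz$ is invariant under dilations. Thus $\cD_R$ adds up the distance of $u$ from a constant over all dyadic scales below $R$.

\subsubsection{Boundedness of the dissipation}

\begin{proposition}\label{Hthm}
$\cD_{R_0}\in L^1(I)$.
\end{proposition}

\begin{proof}
Let $r<R_0$. Let $\chi$ be the continuous function which equals $1$ on $[r,R_0]$, vanishes outside $[r/2,2R_0]$, and is affine on the two remaining intervals. We apply Lemma \ref{Ren} with $\psi=0$ and $\omega=\chi^2/x$, taking $\beta(s)=\log s$ for $s\ge1$ and $\beta(s)=s-1$ for $s\le1$.

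Since $0\le\log f\le xf+\log(1/x)$ on the support of $\chi$, the integral $\int x^{-1/2}\chi^2\log f$ is bounded independently of $r$. We drop all gain terms except $nf_\delta*f_\delta$, and obtain
\begin{equation}\label{H1}
\int_In\,\mathcal I_\delta\,dt\le C+\int_I\int_0^1\Big(n+\frac{\nu}x\Big)dx\,dt+C_r\sqrt\delta,
\end{equation}
where
$$\mathcal I_\delta=\int\frac{\chi^2}u\,f_\delta*f_\delta\,dx-4\int_\delta^\infty f(y)\int_y^\infty\frac{\chi(x)^2}x\,dx\,dy .$$

\medskip\noindent{\bf Step 1: The contribution of $C_{22}$.} By \eqref{nu} and \eqref{ell}, $\int_0^1\nu\,dx/x\le C(1+\Gamma)$. This is integrable on $I$ by Corollary \ref{Cor}.

\medskip\noindent{\bf Step 2: The contribution of $C_{12}$.} Using the symmetry $y\leftrightarrow x-y$, we have for $x>2\delta$
$$f_\delta*f_\delta(x)=2\int_\delta^\infty f(y)\frac{u(x+y)}{x+y}\,dy+2\int_\delta^{x-\delta}f(y)\frac{u(x-y)}x\,dy .$$
Hence the first term of $\mathcal I_\delta$ equals
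$$2\int_\delta^\infty\!\!\int_\delta^\infty\frac{f(y)}{x+y}\Big[\chi(x)^2\frac{u(x+y)}{u(x)}+\chi(x+y)^2\frac{u(x)}{u(x+y)}\Big]dx\,dy .$$
The bracket is at least $2\chi(x)\chi(x+y)$. Where both values of $\chi$ equal $1$, we keep the excess. This gives
\begin{equation}\label{H2}
\mathcal I_\delta\ge2\iint_{\substack{x>r,\ y>\delta\\x+y<R_0}}\frac{f(y)}{x+y}\,\frac{(u(x+y)-u(x))^2}{u(x)\,u(x+y)}\,dx\,dy+4\int_\delta^\infty f(y)e(y)\,dy,
\end{equation}
with
$$e(y)=\int_0^\infty\frac{\chi(x+y)\big(\chi(x)-\chi(x+y)\big)}{x+y}\,dx .$$
The last integrand is negative only if $x<r$ and $x+y>r/2$. Moreover, $\chi(x+y)-\chi(x)\le\min\{1,2y/r\}$. Hence $e(y)\ge-4\min\{y/r,r/y\}$. By \eqref{Zbound}, the last term of \eqref{H2} is at least $-CZ$, which is integrable on $I$.

\medskip\noindent{\bf Step 3: Conclusion.} In the first term of \eqref{H2}, we have $f(y)\ge c/(x+y)$. We insert \eqref{H2} into \eqref{H1}, and let $\delta\to0$ and then $r\to0$.
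\end{proof}

\subsubsection{Estimating the flux}

Let
$$\bar u_\rho=\frac1\rho\int_0^\rho u,\qquad o_\rho=\frac1\rho\int_0^\rho|u-\bar u_\rho|,\qquad c_*=\int_0^1\frac{(1-x)^3}{\sqrt x}\,dx .$$

\begin{lemma}\label{Flux}
Fix $t\in I$ and $r>0$, and suppose that $G_t((0,\rho])\le\lambda\sqrt\rho$ for all $\rho\ge r$. Let $K\ge2$ be a power of $2$, with $4Kr\le R\le R_0$. Then $\bar u_r\le\lambda$ and
\begin{align}
\sum_{j\ge0,\ 2^jr\le R}o_{2^jr}^2&\le3\lambda^2\cD_R,\label{F0}\\
\big|r^{-1/2}m_r-c_*\bar u_r\big|&\le3ZK^{-1/2}+\lambda\sqrt{3K\cD_R},\label{F1}\\
\Big|\Pi_r-\frac{\pi^2}6\bar u_r^2\Big|&\le C\lambda^2\big(K^{-1}+\cD_R\big)+C_K\lambda^2\sqrt{\cD_R}+2\,\Xi_{r,R},\label{F2}
\end{align}
where $\Xi_{r,R}=(F\otimes F)\big(\{x,y\ge R/4,\ |x-y|\le r\}\big)$.
\end{lemma}

\begin{proof}
For $\rho\ge r$ we have $\bar u_\rho\le\rho^{-1/2}G((0,\rho])\le\lambda$ and $o_\rho\le2\lambda$. By the Cauchy--Schwarz inequality,
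$$o_\rho^2\le\Big(\frac1{\rho^2}\int_0^\rho\!\!\int_0^\rho|u(x)-u(z)|\Big)^2\le\frac{2\bar u_\rho^2}{\rho^2}\iint_{x<z<\rho}\frac{(u(x)-u(z))^2}{u(x)u(z)} .$$
Summing over $\rho=2^jr$ gives \eqref{F0}. The left hand side of \eqref{F1} is at most $r^{-1/2}\int_0^r|u-\bar u_r|x^{-1/2}dx$. Splitting this integral at $r/K$ gives the bound $3ZK^{-1/2}+\sqrt K\,o_r$, and \eqref{F1} follows.

For \eqref{F2}, we compare $f$ with $\tilde f=\bar u_r/x$. Setting $y=\vartheta x$ and using Frullani's formula, we get
$$\iint\Lambda\varphi_r\,\frac{dx\,dy}{xy}=-2\int_0^1\log(1-\vartheta^2)\,\frac{d\vartheta}\vartheta=\frac{\pi^2}6 .$$
We also have
$$0\le\Lambda\varphi_r\le2\cdot\one_{|x-y|\le r},\qquad\Lambda\varphi_r\le C(x\wedge y)^2/r^2 .$$
We split the domain of integration into three regions.
\begin{itemize}
\item \emph{Region $x\wedge y\le r/K$.} Only $x,y\le2r$ contribute, and $\Lambda\varphi_r\le C\sqrt{xy}/(Kr)$. So $f$ and $\tilde f$ each contribute at most $C\lambda^2/K$.
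\item \emph{Region $r/K<x\wedge y\le Kr$.} Only $x,y\in(r/K,2Kr)$ contribute. Since $|\bar u_r-\bar u_{2Kr}|\le2Ko_{2Kr}$, on this interval we have $\int|f-\tilde f|\le C_Ko_{2Kr}$ and $\int(f+\tilde f)\le C_K\lambda$. By \eqref{F0}, the two contributions differ by at most $C_K\lambda^2\sqrt{\cD_R}$.
\item \emph{Region $x\wedge y>Kr$.} The contribution of $\tilde f$ is at most $C\lambda^2/K$. For $f$, consider $x\wedge y\in(\rho,2\rho]$, where $\rho=2^jKr\le R/4$. Only $x,y\in(\rho,4\rho)$ contribute. On this interval, $f\le\lambda/\rho+h$, where $h=|u-\bar u_{4\rho}|/\rho$ has integral at most $4o_{4\rho}$. So this piece contributes at most $C(\lambda^2r/\rho+o_{4\rho}^2)$. By \eqref{F0}, the sum over $j$ is at most $C\lambda^2(K^{-1}+\cD_R)$. The remaining pairs satisfy $x\wedge y>R/4$, and contribute at most $2\,\Xi_{r,R}$.
\end{itemize}
Adding the three estimates gives \eqref{F2}.
\end{proof}

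\subsection{Proof of Theorem \ref{Main}}\label{SecProof}

Part (i) follows from Corollary \ref{Cor} and Propositions \ref{Lower} and \ref{AC}. Corollary \ref{Cor} also gives the first two claims of (iii). It remains to prove (ii) and \eqref{Growth}.

By Propositions \ref{Max} and \ref{Hthm}, almost every $t\in(t_0,t_1)$ has the following properties:
\begin{itemize}
\item $\sigma^*(t)<\infty$, $\cD_{R_0}(t)<\infty$, and $n$ is differentiable at $t$;
\item $t$ is a Lebesgue point of $Z$, and of $\cD_R$ for every $R=2^{-k}R_0$, $k\ge0$.
\end{itemize}
Fix such a $t$. Note that $\cD_R(t)\to0$ as $R\to0$. The natural time scale of $C_{12}$ at energy $r$ is $\sqrt r$, so we set
$$z_r(s)=r^{-1/2}m_r(t+\sqrt r\,s),\qquad s\ge0 .$$

\subsubsection{The rescaled balance of mass}

Fix $L>0$, and let $I_r=[t,t+L\sqrt r]$, with $r$ so small that $I_r\subset I$. By \eqref{Cone}, the hypothesis of Lemma \ref{Flux} holds at all times in $I_r$, with $\lambda=C(1+L)\sigma^*(t)$. In particular, $0\le z_r\le\lambda$ on $[0,L]$. A dyadic decomposition also gives $\Theta_r\le C\lambda\log(2/r)+N$ on $I_r$. Hence $\sup_{I_r}|\cR_r|\to0$ by \eqref{BalBounds}.

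For fixed $R$, we also have $\sup_{I_r}\Xi_{r,R}\to0$. Indeed, $\Xi_{\epsilon,R}$ is upper semicontinuous in time, by the weak continuity of $G$. So the upper limit is at most $\Xi_{\epsilon,R}(t)$ for every $\epsilon>0$. This tends to $0$ with $\epsilon$, because $F_t$ has no atoms.

We now average \eqref{F1} and \eqref{F2} over $I_r$, using Jensen's inequality for $\sqrt{\cD_R}$. Letting $r\to0$, then $R\to0$, and then $K\to\infty$, we find
$$\frac1{|I_r|}\int_{I_r}\Big(\big|r^{-1/2}m_r-c_*\bar u_r\big|+\Big|\Pi_r-\frac{\pi^2}6\bar u_r^2\Big|\Big)\longrightarrow0 .$$
Integrate \eqref{Bal} from $t$ to $t+\sqrt r\,s$ and divide by $\sqrt r$. Since $n$ is differentiable at $t$ and $M$ is continuous, we obtain, uniformly for $s\in[0,L]$,
\begin{equation}\label{Limit}
z_r(s)=z_r(0)+\int_0^s\big(\alpha_tz_r^2-\mu_t\big)+o(1)\qquad\mbox{as }r\to0,
\end{equation}
where
$$\alpha_t=\frac{\pi^2n(t)}{6c_*^2}>0,\qquad\mu_t=n'(t)+n(t)M(t).$$

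\subsubsection{Identifying the limit}

By \eqref{Limit} and the Arzel\`a--Ascoli theorem, every sequence $r\to0$ has a subsequence along which $z_r$ converges locally uniformly on $[0,\infty)$. The limit is a nonnegative global solution of
$$z'=\alpha_tz^2-\mu_t .$$
If $z'(0)>0$, this solution blows up in finite time. If $z'(0)<0$, then $z'\le z'(0)$ as long as $z\ge0$, so $z$ becomes negative. Therefore $\alpha_tz(0)^2=\mu_t$. This does not depend on the sequence, so $\mu_t\ge0$ and $z_r(0)\to\sqrt{\mu_t/\alpha_t}$.

Define $a(t)=c_*^{-1}\sqrt{\mu_t/\alpha_t}$. Then \eqref{Growth} holds. By \eqref{F0} and \eqref{F1} at time $t$, we have $o_r(t)\to0$ and $\bar u_r(t)\to a(t)$, which is \eqref{MainLimit}. Summing \eqref{MainLimit} over dyadic intervals gives $G_t((0,r])\sim2a(t)\sqrt r$.

Finally, $a\ge c$ on $I$ by (i), and $a\in L^2(I)$ by \eqref{Growth}, since $n'\in L^1(I)$. The quantity in \eqref{MainLimit} is at most $Z+a$, so it also converges in $L^p(I)$ for $p<2$. \qed

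\section{Proof of Theorem \ref{Comp}}\label{Sec3}

We shall prove the theorem with $A=C_*(1+Z)$, where $C_*$ depends only on $N$ and $E$. Other constants may depend on $\psi$. Set
$$w=\min\{f,\psi\},\qquad D=F-w\,dx\ge0,\qquad S=\{f<\psi\},$$
and
$$X(t)=\int\sqrt x\,\psi\,(\psi-f)_+\,dx .$$
Then $X(t_0)=0$, and we must show that $X$ vanishes on $I$. Since $0\le\psi-w\le\psi$ and $x_0\le1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{L1}
\|\psi-w\|_{L^1}\le\sqrt{2X}.
\end{equation}
For $0<r<1$, let $\chi_r$ be $0$ on $[0,r/2]$, affine on $[r/2,r]$, and $1$ on $[r,\infty)$. Apply Lemma \ref{Ren} with $\beta(s)=\min\{s,0\}$ and $\omega=\chi_r\psi$. Using $(\psi-f)_+\le\psi\one_S$, we get
\begin{equation}\label{Kato}
\begin{aligned}
&\Big[\int\sqrt x\,\chi_r\psi\,(\psi-f)_+\Big]_s^t\\
&\qquad\le\int_s^t\!\!\int_S\chi_r\psi\Big(\sqrt x\big(\partial_t\psi+(\partial_t\psi)_+\big)-P^{ac}_\delta+\nu_\delta w\Big)+C_r\sqrt\delta .
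\end{aligned}
\end{equation}
The rest of the proof has four parts.

\medskip\noindent{\bf Part 1: A symmetric kernel inequality.} Let $k(x,dx')$ be a bounded nonnegative kernel such that the measure $k(x,dx')dx$ is symmetric. Write $kh(x)=\int h(x')k(x,dx')$. We claim that
\begin{equation}\label{Sturm}
\int_S\chi_r\psi\,kw\,dx\ge\int_S\chi_rw\,k\psi\,dx-\|\psi\|_\infty^2\iint|\chi_r(x)-\chi_r(x')|\,k(x,dx')dx .
\end{equation}
Consider $\psi(x)w(x')-w(x)\psi(x')$. For $x\in S$ and $x'\notin S$, it equals $(\psi(x)-w(x))\psi(x')\ge0$. On $S\times S$ it is antisymmetric and bounded by $\|\psi\|_\infty^2$, so there $\chi_r(x)$ may be replaced by $\frac12(\chi_r(x)-\chi_r(x'))$. This proves \eqref{Sturm}.

\medskip\noindent{\bf Part 2: Estimating $C_{12}$.} We have $F_\delta*F_\delta\ge w_\delta*w_\delta+2D_\delta*w_\delta$, and the right hand side is absolutely continuous. Since $w$ is bounded, replacing $w_\delta$ by $w$ changes its integral over $[r/2,1]$ by at most $C_r\delta$. Up to this error, the quadratic terms of $C_{12}$ contribute to $P_\delta^{ac}-\nu_\delta w$ at least
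$$nQ[w]+2n\int_{(\delta,\infty)}\big(k_yw-2w\one_{x>y}\big)D(dy),\qquad k_yh(x)=h(x+y)+h(|x-y|).$$
The kernel $k_y$ is symmetric. Since $\psi$ is convex and nonnegative, $k_y\psi\ge2\psi\one_{x>y}$. For $k_y$, the last integral in \eqref{Sturm} is at most $C\min\{y,r\}\le C\sqrt{ry}$. Hence
$$\int_{(\delta,\infty)}\int_S\chi_r\psi\,\big(k_yw-2w\one_{x>y}\big)\,dx\,D(dy)\ge-C\sqrt r .$$
Moreover, by $w\le\psi$, \eqref{L1} and $(\mathfrak B)$, we have on $S$
$$Q[w]\ge Q[\psi]-C\sqrt X,\qquad F((x,\infty))\ge\int_x^\infty\psi+c_0-\sqrt{2X}.$$
The linear loss term satisfies $nxw\le N\sqrt x\,\psi$.

\medskip\noindent{\bf Part 3: Estimating $C_{22}$.} In \eqref{H}, we keep only the cubic terms with $w$ in one of the first two slots and $D$ in the other two. They have the density
$$\iint k_{y,z}w(x)\,D(dy)D(dz),\qquad k_{y,z}h(x)=W_+h(x+d)+W_-h(x-d).$$
The kernel $k_{y,z}$ is symmetric, and
$$k_{y,z}\psi(x)\ge\ell(x;y,z)\,\psi(x).$$
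Indeed, if $x\le y\vee z$, then $\ell=W_-$, and $\psi$ is nonincreasing by $(\mathfrak A)$. If $x>y\vee z$, then $W_+=W_-\ge\ell/2$, and $\psi$ is convex. For $k_{y,z}$, the last integral in \eqref{Sturm} is at most $Cr(yz)^{1/6}$. So these gain terms dominate the part of the loss $\nu w$ which is quadratic in $D$, up to an error $Cr\Gamma$ in the integral over $S$.

Since $w(z)\le1/z$, the rest of $\nu(x)$ is at most
$$\nu_0(x)+4\int\Big(\int_{|y-z|<x}\min\{x,y,z\}^{1/2}\,\frac{dz}z\Big)F(dy).$$
For $y\le2x$, the inner integral is at most $\int_0^{3x}(yz)^{1/4}dz/z\le C\sqrt x\,(y/x)^{1/4}$. For $y>2x$, it is at most $4\sqrt x\,(x/y)$. By \eqref{Zbound}, the rest of $\nu(x)$ is therefore at most $C(1+Z)\sqrt x$ on $(0,1]$, with $C$ depending only on $N$ and $E$. We take $C_*$ to be this constant plus $N$.

\medskip\noindent{\bf Part 4: Conclusion.} Parts 2 and 3 give
\begin{align*}
\int_S\chi_r\psi\,\big(P_\delta^{ac}-\nu_\delta w\big)\ge{}&\int_S\chi_r\psi\Big[n\Big(Q[\psi]+2\int_x^\infty\psi+2c_0\Big)-A\sqrt x\,\psi-C\sqrt X\Big]\\
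&-C\sqrt r\,(1+\Gamma)-C_r\delta .
\end{align*}
We insert this into \eqref{Kato}, use $(\mathfrak C)$, and let $\delta\to0$ and then $r\to0$. For all $s<t$ in $I$, we obtain
\begin{equation}\label{Final}
X(t)\le X(s)+\int_s^t\big(C\sqrt X-n_0c_0\big)\Big(\int_S\psi\,dx\Big).
\end{equation}
Since $X$ is bounded, this implies $X(t)\le X(s)+C(t-s)$. So there is $h>0$, independent of $s$, such that $X(s)=0$ forces the first factor in \eqref{Final} to be nonpositive on $[s,s+h]\cap I$. Then \eqref{Final} gives $X=0$ on this interval. Starting from $X(t_0)=0$, we cover $I$ in finitely many steps. \qed

\end{document}
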